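\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{CorollaryA}{Corollary A}
\newtheorem*{CorollaryB}{Corollary B}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{df}[theo]{Definition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cb}{\operatorname{cb}}
\newcommand{\tp}{\operatorname{top}}

\begin{document}

\title[II$_1$ factors with an arbitrary Cowling--Haagerup constant]{II$_1$ factors with an arbitrary \\ Cowling--Haagerup constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $\lambda \in [1, \infty]$ is the Cowling--Haagerup constant of a $2$-generated ICC group, and hence of a separable ${\rm II_1}$ factor. The building blocks are HNN extensions of an abelian group whose constant we compute to be exactly $1 + 1/m$, for any integer $m \geq 1$. They have relative property (T). They also give rise to free Krieger algebras over $L^\infty[0,1]$ which fail the Haagerup property and have constant arbitrarily close to $1$.
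\end{abstract}

\maketitle

\section{Introduction}

In \cite{CH89}, Cowling and Haagerup attached to every locally compact group $G$ a number $\Lambda_{\cb}(G) \in [1, \infty]$. It is the best possible bound on the completely bounded multiplier norms of compactly supported functions converging to $1$, and $G$ is called {\em weakly amenable} when it is finite. For discrete $G$ it depends only on the von Neumann algebra $L(G)$ \cite{Ha16}. The constant equals $1$ for free groups and for lattices in ${\rm SO}(n,1)$ and ${\rm SU}(n,1)$ \cite{Ha79, DH85, Co83}. It equals $2n-1$ for lattices in ${\rm Sp}(n,1)$, $21$ for lattices in ${\rm F}_{4(-20)}$ \cite{CH89}, and $\infty$ in higher rank \cite{Ha16}. Ozawa proved that it is finite for all hyperbolic groups \cite{Oz08}, and weak amenability has become a basic tool in the structure theory of ${\rm II_1}$ factors \cite{OP10, Oz12}. Yet the set of its values has remained unknown. To our knowledge, every finite value computed so far, for a group or for a ${\rm II_1}$ factor, is an odd integer, and no example was known with constant strictly between $1$ and $3$.

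In this paper, we determine this set. Our starting point is the last section of Houdayer and Shlyakhtenko's paper \cite{HS11}. There they consider the {\em free Krieger algebras} $\Phi(Q, \eta)$ of \cite{Sh99}, generated by an abelian algebra $Q$ and a $Q$-valued semicircular element with covariance $\eta$. Their strongly solid factors are of this form and have constant $1$. They also exhibit an $\eta$ for which the constant is $\infty$, and they ask how the approximation properties of $\Phi(Q, \eta)$ depend on $\eta$. That second example comes from automorphisms of $Q$. We use instead automorphisms of several {\em subalgebras} of $Q$. In terms of groups, we replace a semidirect product by an HNN extension. Our main results are the following.

\begin{TheoremA}
For every integer $m \geq 1$, there is a finitely generated ICC group $G_m$, which is an HNN extension of an infinite abelian group $A$, such that
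\begin{equation*}
\Lambda_{\cb}(G_m) = 1 + \frac1m.
\end{equation*}
Moreover, the pair $(G_m, A)$ has relative property {\rm (T)}.
\end{TheoremA}

By combining infinitely many of these groups, we reach every value.

\begin{TheoremB}
For every $\lambda \in [1, \infty]$, there is a $2$-generated ICC group $\Gamma$ with $\Lambda_{\cb}(\Gamma) = \lambda$.
\end{TheoremB}

Cowling conjectured that groups with constant $1$ have the Haagerup property (see \cite{CCJJV}). We do not settle this. Theorem A shows, however, that the hypothesis cannot be relaxed to $\Lambda_{\cb}(G) < 1 + \varepsilon$ for any $\varepsilon > 0$.

The proof of Theorem A has two parts. The group $G_m$ has $r = 2m+1$ stable letters, and the $i$-th one acts on a subgroup $E_i \subset A$. We look for measures on the dual group $\widehat{A}$, concentrated near $0$ but not charging $0$, whose marginal on each $\widehat{E}_i$ is invariant. No probability measure has this property, even approximately, and this is the source of relative property (T). There are {\em signed} measures with this property, of total mass $1$ and total variation at most $\frac{r+1}{r-1}$. In the first part (Theorem \ref{upper}), we show that their Fourier transforms extend along the Bass--Serre tree to multipliers of the whole group, with asymptotically no increase in norm. In the second part (Theorem \ref{lower}), we show that no approximate identity on $G_m$ does better.

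Several ingredients come from earlier work. Radial multipliers on trees are due to Haagerup \cite{Ha79} and Bo\.zejko--Picardello \cite{BP93}. Working on words of bounded length, where crude estimates suffice, is the strategy of Ricard and Xu \cite{RX06}. These works produce the constant $1$. Turning a multiplier into measures by averaging over an amenable subgroup goes back to Haagerup \cite{Ha16} and Ozawa \cite{Oz12}, who used it to produce the constant $\infty$. Our variance estimate is in the spirit of the convexity argument in \cite{Oz12}, and spectral measures are the classical route to relative property (T) \cite{Bu91}. The closest family of groups studied before seems to be the HNN extensions of $\Z^n$ along finite index subgroups, for which Cornulier and Valette showed that the constant is $1$ or $\infty$ \cite{CV15}. Theorem B follows from Theorem A by a diagonal product of wreath products, a device of B.~H.~Neumann and H.~Neumann \cite{Ne37, NN59}.

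For von Neumann algebras, we obtain the following consequences. The first shows that free Krieger algebras do not obey the dichotomy suggested by the examples of \cite{HS11}.

\begin{CorollaryA}
For every integer $m \geq 1$, there is a normal completely positive map $\eta$ on $Q = L^\infty[0,1]$ such that $\Phi(Q, \eta)$ is a ${\rm II_1}$ factor without the Haagerup property and $\Lambda_{\cb}(\Phi(Q, \eta)) = 1 + 1/m$.
\end{CorollaryA}

\begin{CorollaryB}
Every $\lambda \in [1, \infty]$ is the Cowling--Haagerup constant of a separable ${\rm II_1}$ factor, and of a separable unital ${\rm C}^*$-algebra.
\end{CorollaryB}

Section \ref{preliminaries} collects the background. Theorems A and B and Corollary B are proved in Section \ref{proofs}, and Corollary A in Section \ref{krieger}.

\section{Preliminaries}\label{preliminaries}

\subsection{Schur multipliers and weak amenability}

We refer to \cite[Section 12.3 and Appendix D]{BO08} for this material. For a kernel $k : I \times I \to \C$, let $\|k\|_S$ be the least $C \in [0, \infty]$ for which there are maps $p, q$ from $I$ to a Hilbert space with
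\begin{equation*}
k(x,y) = \langle q(y), p(x) \rangle, \qquad \|p(x)\|^2 \leq C, \quad \|q(y)\|^2 \leq C, \qquad \forall x, y \in I.
\end{equation*}
This norm is submultiplicative for the pointwise product, and it is the supremum of the norms of the restrictions of $k$ to finite subsets of $I$. If $\alpha, \beta$ are partially defined maps on $I$, the indicator function of $\{(x,y) : \alpha(x) = \beta(y)\}$ has norm at most $1$. By taking direct sums of factorizations, we get the following estimate. If $(t_j)$ is a finite probability vector, $\|k_j\|_S \leq M$ and $u_j : I \to \{0,1\}$, then
\begin{equation}\label{rare}
\Big\| (x,y) \mapsto \sum_j t_j u_j(x) k_j(x,y) \Big\|_S \leq M \sup_{x \in I} \Big( \sum_j t_j u_j(x) \Big)^{1/2}.
\end{equation}
The same holds with $u_j(y)$ in place of $u_j(x)$ on the left.

For a function $\phi$ on a countable group $G$, set $\|\phi\|_{\cb} = \|(x,y) \mapsto \phi(x^{-1}y)\|_S$.

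\begin{df}[Cowling \& Haagerup, \cite{CH89}]
The constant $\Lambda_{\cb}(G)$ is the infimum of the numbers $C$ for which there are finitely supported functions $\phi_n : G \to \C$ with $\phi_n \to 1$ pointwise and $\|\phi_n\|_{\cb} \leq C$.
\end{df}

For an abelian group $A$, we write $\|\varphi\|_B$ for the total variation of the measure on $\widehat{A}$ whose Fourier transform is $\varphi$. This norm dominates $\|\varphi\|_{\cb}$, is submultiplicative, and does not increase under composition with a homomorphism. The indicator function of a subgroup has norm $1$.

\begin{prop}\label{permanence}
Let $G, H$ be countable groups.
\begin{enumerate}
\item $\Lambda_{\cb}(G)$ is the supremum of the constants of the finitely generated subgroups of $G$.
\item $\Lambda_{\cb}(G \times H) = \Lambda_{\cb}(G) \Lambda_{\cb}(H)$.
\item If $N \subset G$ is normal and $G/N$ is amenable, then $\Lambda_{\cb}(G) = \Lambda_{\cb}(N)$.
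\item $\Lambda_{\cb}(L(G)) = \Lambda_{\cb}({\rm C}^*_r(G)) = \Lambda_{\cb}(G)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows by restricting multipliers and extending them by zero. Part (2) is proved in \cite[Section 1]{CH89} and part (4) in \cite{Ha16}. We recall the standard proof of (3). Fix a section $\sigma : G/N \to G$ and set $c(g, z) = \sigma(gz)^{-1} g \sigma(z) \in N$. For a finitely supported $\phi$ on $N$ and a finite set $F \subset G/N$, put $\phi'(g) = |F|^{-1} \sum_{z \in F \cap g^{-1}F} \phi(c(g,z))$. Then $\phi'$ is finitely supported and
\begin{equation*}
\phi'(x^{-1}y) = \frac{1}{|F|} \sum_{z \in xF \cap yF} \phi\big( c(x, x^{-1}z)^{-1} c(y, y^{-1}z) \big),
\end{equation*}
so that $\|\phi'\|_{\cb} \leq \|\phi\|_{\cb}$. Let $\phi \to 1$, and then let $F$ run through a F\o lner sequence.
\end{proof}

\subsection{HNN extensions}\label{hnn}

All vector spaces below are over $\Z/2\Z$. Let $A$ be a vector space which is the union of finite subspaces $A_1 \subset A_2 \subset \cdots$. Let $\mathcal{S}$ be a finite set. For each $s \in \mathcal{S}$, let $E_s \subset A$ be a subspace and $\kappa_s$ an automorphism of $E_s$. We consider the HNN extension
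\begin{equation*}
G = \langle A, \mathcal{S} \mid s a s^{-1} = \kappa_s(a), \ \forall s \in \mathcal{S}, \ \forall a \in E_s \rangle.
\end{equation*}
Computations that take place inside $A$ are written additively.

The elements $s^{\pm 1}$ are called {\em letters}. The vertices of the Bass--Serre tree \cite{Se80} are the cosets $gA$, and $gA$ is joined to $g \sigma A$ for every letter $\sigma$. We take $o = A$ as the root and write $|g| = d(o, go)$. An oriented edge $e = (v, v')$ carries a unique letter $\sigma_e = s^{\pm 1}$ for which
\begin{equation*}
\Sigma_e = \{ g \in v : g \sigma_e \in v' \}
\end{equation*}
is nonempty, and this set is a left coset of $E_s$. The reversed edge has letter $\sigma_e^{-1}$ and coset $\Sigma_e \sigma_e$. A word $g = a_0 \sigma_1 a_1 \cdots \sigma_d a_d$ with $a_j \in A$ is {\em reduced} if $|g| = d$.

\begin{lem}\label{crude}
Let $d \geq 0$ and let $1_d$ be the indicator function of $\{g : |g| = d\}$.
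\begin{enumerate}
\item $\|1_d\|_{\cb} \leq 2(d+1)$.
\item Let $f : G \to \C$. Assume that for every sequence of letters $\sigma = (\sigma_1, \dots, \sigma_d)$ there is a function $f_\sigma$ on $A^{d+1}$ such that $f(a_0 \sigma_1 \cdots \sigma_d a_d) = f_\sigma(a_0, \dots, a_d)$ whenever this word is reduced. Then $\|1_d f\|_{\cb} \leq 2(d+1) \sum_\sigma \|f_\sigma\|_B$.
\end{enumerate}
\end{lem}

\begin{proof}
For $0 \leq j \leq d$, let $I_j$ be the set of pairs $(x,y)$ such that the paths from $xo$ and $yo$ to $o$ first meet after $j$ and $d-j$ steps respectively. This means that they agree after $j$ and $d-j$ steps, but not one step earlier. Hence $\|1_{I_j}\|_S \leq 2$, which proves (1).

For (2), fix $j$ and $\sigma$, and choose a point $q_v$ in each coset $v$. For $(x,y) \in I_j$, the meeting vertex $v$ is a function of $x$ alone, and also a function of $y$ alone. Requiring that the geodesic from $xo$ to $yo$ carry the letters $\sigma$ imposes separate conditions on $x$ and $y$. Under these conditions, choose reduced words $x^{-1} q_v = a_0 \sigma_1 \cdots \sigma_j a_j'$ and $q_v^{-1} y = a_j'' \sigma_{j+1} \cdots \sigma_d a_d$, depending only on $x$ and only on $y$ respectively. Their concatenation is a reduced word for $x^{-1}y$. A character of $A^{d+1}$, evaluated at $(a_0, \dots, a_j' + a_j'', \dots, a_d)$, is the product of a unimodular function of $x$ and a unimodular function of $y$. So this part of the kernel has norm at most $2\|f_\sigma\|_B$. Now sum over $j$ and $\sigma$.
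\end{proof}

\section{Proof of Theorems A and B}\label{proofs}

\subsection{The groups $G_m$}\label{groups}

Let $V_n$ be a vector space of dimension $n$. An automorphism $\kappa$ of an abelian group acts on its characters by $\kappa\chi = \chi \circ \kappa^{-1}$.

\begin{lem}\label{wander}
Let $n \geq 1$ and let $U$ be the space of characters of $V_n \oplus V_{n+1}$ that are trivial on $V_n$. There is an irreducible automorphism $\kappa$ of $V_n \oplus V_{n+1}$ with the following property. For every interval $I$ of at most $2n+1$ integers, each nontrivial character lies in at most six of the spaces $\kappa^c U$, $c \in I$.
\end{lem}

\begin{proof}
Take any automorphism $\kappa$ whose characteristic polynomial is irreducible. For $\chi \neq 0$, the characters $\kappa^{-c}\chi$, $0 \leq c \leq 2n$, are linearly independent. A uniformly random subspace $U'$ of codimension $n$ contains seven given independent vectors with probability at most $2^{-7n}$. There are fewer than $2^{2n+1}$ choices for $\chi$, and fewer than $2^{2n+1}$ choices for seven values of $c$. Since $2^{4n+2-7n} < 1$, some $U'$ has the required property for $I = [0, 2n]$, and hence for all translates of this interval. Finally, conjugate $\kappa$ so that $U'$ becomes $U$.
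\end{proof}

Fix $m \geq 1$ and set $r = 2m+1$. Define
\begin{equation*}
A = \bigoplus_{n \geq 1} V_n^r, \qquad A_n = \bigoplus_{k \leq n} V_k^r.
\end{equation*}
Inside $V_n^r$, let $V_{n,i}$ be the $i$-th coordinate axis and let $\Delta_n$ be the diagonal. Both are copies of $V_n$. For $1 \leq i \leq r$, put
\begin{equation*}
B_{i,0} = V_{1,i}, \qquad B_{i,n} = \Delta_n \oplus V_{n+1,i} \quad (n \geq 1), \qquad E_i = \bigoplus_{n \geq 0} B_{i,n}.
\end{equation*}
Let $\kappa_i$ be the automorphism of $E_i$ which is the identity on $B_{i,0}$ and acts on $B_{i,n} \cong V_n \oplus V_{n+1}$ as in Lemma \ref{wander}, with the same choice for all $i$. We set
\begin{equation*}
G_m = \langle A, s_1, \dots, s_r \mid s_i a s_i^{-1} = \kappa_i(a), \ \forall a \in E_i \rangle.
\end{equation*}
The cyclic permutation of the $r$ coordinates and of the $s_i$ is an automorphism of $G_m$. Let $H_m = G_m \rtimes \Z/r\Z$ be the corresponding semidirect product. It acts on the Bass--Serre tree of $G_m$.

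Since $r \geq 3$, each $E_i$ has infinite index in $A$, and $E_i \cap E_j = \Delta := \bigoplus_n \Delta_n$ for $i \neq j$.

\begin{lem}\label{icc}
The group $G_m$ is finitely generated and $H_m$ is generated by three elements. If $H$ is either of these groups, every nontrivial element of $H$ has infinitely many conjugates under $[H,H]$.
\end{lem}

\begin{proof}
By irreducibility, the conjugates of $\Delta_n$ under $\langle s_i \rangle$ span $B_{i,n} \supset V_{n+1,i}$. So $A_n$ and the $s_i$ generate a subgroup containing $A_{n+1}$. Hence $G_m$ is generated by $A_1$ and the $s_i$. Likewise, $H_m$ is generated by $s_1$, the generator of $V_{1,1}$ and the cyclic permutation.

The elements with finitely many conjugates under $[H,H]$ form a normal subgroup $Z$ of $H$. Since $\kappa_i - 1$ is invertible on $B_{i,n}$ for $n \geq 1$, the group $[H,H]$ contains $\bigoplus_{n \geq 2} V_n^r$. So every $h \in Z$ commutes with a finite index subgroup of $A$. If $ho \neq o$, that subgroup fixes an edge at $o$ and lies in some $E_i$, which is impossible. Thus $h \in A \rtimes \Z/r\Z$. A nontrivial cyclic permutation does not fix a finite index subgroup of $A$ pointwise, so $Z \subset A$. By normality, $Z \subset \bigcap_i E_i = \Delta$ and $Z$ is $\kappa_1$-invariant. Its projection to $B_{1,n}$ is then an invariant subspace contained in $\Delta_n$, hence zero. So $Z$ is trivial.
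\end{proof}

\subsection{The key result}

The following upper bound holds for all the HNN extensions of Subsection \ref{hnn}.

\begin{theo}\label{upper}
Let $A$, $(A_n)$ and $G$ be as in Subsection \ref{hnn}. Assume that there are a constant $C$ and functions $\varphi_n : A \to \C$, $n \geq 1$, such that:
\begin{enumerate}
\item $\varphi_n(0) = 1$, and $\varphi_n$ is constant on the cosets of $A_n$ and vanishes outside $A_{n+1}$;
\item $\varphi_n(\kappa_s(a)) = \varphi_n(a)$, for all $s \in \mathcal{S}$ and $a \in E_s$;
\item $\|\varphi_n\|_B \leq C$.
\end{enumerate}
Then $\Lambda_{\cb}(G) \leq C$.
\end{theo}

\begin{proof}
For each $s$, choose an increasing sequence of complements of $E_s \cap A_n$ in $A_n$. This gives a linear projection $p_s : A \to E_s$ with $p_s(A_n) \subset A_n$ for all $n$. Each coset of $E_s$ in $A$ has a unique representative in $\ker p_s$. This representative lies in $A_n$ if and only if the coset meets $A_n$.

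We transport each $x \in G$ to all the vertices of the tree, that is, we define points $x_v \in v$. Start with $x_{xo} = x$. Let $e = (v, v')$ be an edge pointing away from $xo$, with $\sigma_e = s^{\pm 1}$. Let $a(x,e)$ be the unique element of $\ker p_s$ such that $x_v \, a(x,e) \in \Sigma_e$, and set
\begin{equation*}
x_{v'} = x_v \, a(x,e) \, \sigma_e.
\end{equation*}
Let $T_n(x)$ be the subtree of those vertices $v$ such that $a(x,e) \in A_n$ for every edge $e$ of the geodesic from $xo$ to $v$. These constructions commute with left translations.

If both ends of an edge $e = (v, v')$ belong to $T_n(x)$, then
\begin{equation}\label{edge}
\exists g \in \Sigma_e : \qquad x_v \in g A_n \quad \mbox{and} \quad x_{v'} \in g \sigma_e A_n.
\end{equation}
Indeed, take $g = x_v a(x,e)$ if $e$ points away from $xo$, and $g = x_v$ otherwise.

\begin{claim}\label{welldefined}
The number $\varphi_n(x_v^{-1} y_v)$ does not depend on $v \in T_n(x) \cap T_n(y)$.
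\end{claim}

\begin{proof}[Proof of Claim \ref{welldefined}]
The intersection is a subtree, so it suffices to compare the two ends of one of its edges $e = (v,v')$. Let $g, h \in \Sigma_e$ be given by \eqref{edge} for $x$ and $y$. By assumption (1), the two values are $\varphi_n(g^{-1}h)$ and $\varphi_n(\sigma_e^{-1} g^{-1}h \sigma_e)$. Since $g^{-1}h \in E_s$, they agree by assumption (2).
\end{proof}

Let $k_n(x,y)$ be this common value, and put $k_n(x,y) = 0$ if the intersection is empty. By left invariance, $k_n(x,y) = \widetilde{\varphi}_n(x^{-1}y)$ for a function $\widetilde{\varphi}_n$ on $G$. If $T_n(x)$ and $T_n(y)$ intersect, they do so on the geodesic from $xo$ to $yo$. It follows that if $\widetilde{\varphi}_n(g) \neq 0$ and $|g| = d$, then $g$ has a reduced word with all $a_j \in A_{n+1}$. Hence $1_d \widetilde{\varphi}_n$ is finitely supported. Also, for fixed $g$ and large $n$, we have $go \in T_n(1)$ and $\widetilde{\varphi}_n(g) = 1$.

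\begin{claim}\label{bounded}
For every $d$, we have $\sup_n \|1_d \widetilde{\varphi}_n\|_{\cb} < \infty$.
\end{claim}

\begin{proof}[Proof of Claim \ref{bounded}]
Fix the letters $\sigma_1, \dots, \sigma_d$. Let $x = 1$ and let $y = a_0 \sigma_1 \cdots \sigma_d a_d$ be reduced. Put $q_0 = 1$, $q_{j+1} = q_j a_j \sigma_{j+1}$ and $v_j = q_j o$, and write $x_{v_j} = q_j \alpha_j$ and $y_{v_j} = q_j \beta_j$ with $\alpha_j, \beta_j \in A$. Let $p$ be the projection associated with $\sigma = \sigma_{j+1}$. Then $\alpha_0 = 0$, $\beta_d = a_d$ and
\begin{equation*}
\alpha_{j+1} = \sigma^{-1} p(\alpha_j - a_j) \sigma, \qquad \beta_j = a_j + \sigma p(\beta_{j+1}) \sigma^{-1}.
\end{equation*}
The elements $a(x, \cdot)$ and $a(y, \cdot)$ attached to the edge between $v_j$ and $v_{j+1}$ are $(1-p)(a_j - \alpha_j)$ and $(p-1)\beta_{j+1}$. All these expressions are linear in $(a_0, \dots, a_d)$. So the conditions $v_j \in T_n(x)$ and $v_j \in T_n(y)$ are given by subgroups $X_j$ and $Y_j$ of $A^{d+1}$, with $X_{j+1} \subset X_j$. Set $X_{d+1} = \emptyset$. Evaluating at the last $v_j$ that lies in $T_n(x)$, we get
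\begin{equation*}
\widetilde{\varphi}_n(y) = \sum_{j=0}^d (1_{X_j} - 1_{X_{j+1}}) \, 1_{Y_j} \, \varphi_n(\beta_j - \alpha_j).
\end{equation*}
As a function on $A^{d+1}$, the right side has norm $\|\cdot\|_B \leq 2(d+1)C$. Now apply Lemma \ref{crude}(2).
\end{proof}

Fix $0 < \rho < 1$ and an integer $D$, and let $\theta(g) = \rho^{|g|}$ if $|g| \leq D$ and $\theta(g) = 0$ otherwise. For $J \geq 1$, define the finitely supported function
\begin{equation*}
\phi_J(g) = \theta(g) \rho^{|g|} \, \frac1J \sum_{n = J+1}^{2J} \widetilde{\varphi}_n(g).
\end{equation*}
We are going to show that
\begin{equation}\label{goal}
\limsup_{J \to \infty} \|\phi_J\|_{\cb} \leq C \|\theta\|_{\cb}.
\end{equation}

Declare each edge of the tree {\em open} with probability $\rho$, independently, and call the resulting configuration $\omega$. Choose $n$ uniformly in $\{J+1, \dots, 2J\}$, independently of $\omega$. Let $k_{n,\omega}(x,y)$ be equal to $k_n(x,y)$ if $xo$ and $yo$ are in the same open cluster, and to $0$ otherwise. Then
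\begin{equation*}
\phi_J(x^{-1}y) = \theta(x^{-1}y) \, \E\big[k_{n,\omega}(x,y)\big].
\end{equation*}
Let $T(x)$ be the intersection of $T_n(x)$ with the open cluster of $xo$. Let $\tp(x)$ be the vertex of $T(x)$ closest to $o$. It lies on the path from $xo$ to $o$. Note that $k_{n,\omega}(x,y) = \varphi_n(x_v^{-1}y_v)$ for any $v \in T(x) \cap T(y)$, and that $k_{n,\omega}(x,y) = 0$ if there is no such $v$. Define
\begin{equation*}
k'_{n,\omega}(x,y) = \begin{cases} \varphi_n(x_v^{-1} y_v) & \mbox{if } \tp(x) = \tp(y) = v, \\ 0 & \mbox{if } \tp(x) \neq \tp(y). \end{cases}
\end{equation*}
This kernel is block diagonal, and each block is pulled back from $\varphi_n$. Hence $\|k'_{n,\omega}\|_S \leq C$.

Call $x$ {\em critical} if the initial open segment of the path from $xo$ to $o$ contains an edge $e$ with $a(x,e) \in A_{n+1} \setminus A_n$. The $j$-th edge of the path belongs to that segment with probability $\rho^j$, and it satisfies the last condition for at most one value of $n$. So $x$ is critical with probability at most $\frac{1}{J(1-\rho)}$.

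\begin{claim}\label{agree}
If neither $x$ nor $y$ is critical, then $k_{n,\omega}(x,y) = k'_{n,\omega}(x,y)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{agree}]
The equality is clear if $\tp(x) = \tp(y)$. Assume that $\tp(x) \neq \tp(y)$ and $k_{n,\omega}(x,y) \neq 0$. The subtrees $T(x)$ and $T(y)$ intersect. So, after exchanging the roles of $x$ and $y$ if necessary, the edge $e$ from $v = \tp(x)$ towards $o$ is contained in $T(y)$. In particular $e$ is open. It points away from $xo$ and leaves $T(x)$, so $a(x,e) \notin A_n$. On the other hand, \eqref{edge} gives $g \in \Sigma_e$ with $y_v \in g A_n$. Since $\varphi_n(x_v^{-1}y_v) \neq 0$, we have $x_v^{-1}y_v \in A_{n+1}$. Thus the coset $x_v^{-1} \Sigma_e$ meets $A_{n+1}$, which means that $a(x,e) \in A_{n+1}$. So $x$ is critical.
\end{proof}

Put $R_{n,\omega}(x,y) = \theta(x^{-1}y)(k_{n,\omega} - k'_{n,\omega})(x,y)$. The kernel $k_{n,\omega}$ is the product of $k_n$ with the indicator function of an equivalence relation. By Claim \ref{bounded}, we get $\|R_{n,\omega}\|_S \leq M$ for a constant $M$ that does not depend on $n$, $\omega$ or $J$. Let $u$ be the indicator function of the set of critical points. By Claim \ref{agree},
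\begin{equation*}
R_{n,\omega}(x,y) = u(x) R_{n,\omega}(x,y) + u(y) (1 - u(x)) R_{n,\omega}(x,y).
\end{equation*}
On a finite subset of $G$, all these kernels depend on the states of finitely many edges, so $\E$ is a finite convex combination. Applying \eqref{rare} to both terms, we obtain
\begin{equation*}
\|\phi_J\|_{\cb} \leq C\|\theta\|_{\cb} + \frac{2M}{\sqrt{J(1-\rho)}}.
\end{equation*}
This proves \eqref{goal}.

The kernel $\rho^{|x^{-1}y|}$ is the probability that $xo$ and $yo$ are in the same open cluster, so it has norm $1$. By Lemma \ref{crude}(1), we have $\|\theta\|_{\cb} \leq 1 + \sum_{d > D} 2(d+1)\rho^d$. Moreover $\phi_J(g) \to \theta(g)\rho^{|g|}$ as $J \to \infty$. Choosing first $\rho$ close to $1$, then $D$ large, and then $J$ large, we get $\Lambda_{\cb}(G) \leq C$.
\end{proof}

\subsection{The lower bound}

We return to the notation of Subsection \ref{groups}. Let $X = \widehat{A}$, and denote the trivial character by $0$. Let $T \subset X$ be a set which {\em depends only on $E_i$}, meaning that it is the preimage of a subset $T_0 \subset \widehat{E}_i$. We then write $\kappa_i^c T$ for the preimage of $\kappa_i^c T_0$.

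Put $\Delta_0 = \{0\}$. For $n \geq 0$, let $S_{i,n}$ be the set of characters which are trivial on $B_{i,0}, \dots, B_{i,n-1}$ and on $\Delta_n$, and nontrivial on $V_{n+1,i}$. This set is clopen, does not contain $0$, and depends only on $E_i$. Let $S_i = \bigsqcup_{n \geq 0} S_{i,n}$. We will use two facts.

First, a nontrivial character is nontrivial on some axis of the first summand $V_{n+1}^r$ on which it is nontrivial. It therefore lies in some $S_{i,n}$. Thus
\begin{equation}\label{cover}
S_1 \cup \dots \cup S_r = X \setminus \{0\}.
\end{equation}
Secondly, for a character in $\kappa_i^c S_{i,n}$, the first block on which it is nontrivial is $B_{i,n}$. So Lemma \ref{wander} shows that, for every interval $I$ of $K$ integers,
\begin{equation}\label{overlap}
\sum_{c \in I} \sum_{n \geq K} 1_{\kappa_i^c S_{i,n}} \leq 6.
\end{equation}

\begin{theo}\label{lower}
Let $\phi_k : G_m \to \C$ be functions converging pointwise to $1$. Assume that for each $k$ there are a unitary representation $\pi_k$ of $A$ without nonzero invariant vectors, and vectors $\xi^k_x, \zeta^k_x$ $(x \in G_m)$ of norm at most $\sqrt{C}$, such that
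\begin{equation}\label{coefficient}
\phi_k(x^{-1} a y) = \langle \pi_k(a) \zeta^k_y, \xi^k_x \rangle, \qquad \forall a \in A, \ \forall x, y \in G_m.
\end{equation}
Then $C \geq \frac{r+1}{r-1}$.
\end{theo}

\begin{proof}
Let $P_k$ be the spectral measure of $\pi_k$ on $X$. In a Hilbert space ultraproduct over $k$, we get vectors $\xi_x, \zeta_x$ and a finitely additive projection-valued measure $P(T) = (P_k(T))_k$ on the Borel subsets of $X$, with $P(\{0\}) = 0$. Set $\nu_{x,y}(T) = \langle P(T)\zeta_y, \xi_x \rangle$. The indicator function of a clopen set is a trigonometric polynomial and $\phi_k \to 1$, so
\begin{equation}\label{clopen}
\nu_{x,y}(T) = 1_T(0) \qquad \mbox{for every clopen } T \subset X.
\end{equation}
For $a \in E_i$ we have $(s_i x)^{-1} a (s_i y) = x^{-1} \kappa_i^{-1}(a) y$. Comparing Fourier coefficients for each $k$, we find that for every Borel set $T$ depending only on $E_i$,
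\begin{equation}\label{covariance}
\nu_{s_i^c x, s_i^c y}(\kappa_i^c T) = \nu_{x,y}(T), \qquad \forall c \in \Z.
\end{equation}

Let $\mathcal{X}$ and $\mathcal{Z}$ be the convex hulls of the $\xi_x$ and of the $\zeta_x$. By \eqref{clopen}, $\langle \zeta, \xi \rangle = 1$ for all $\xi \in \mathcal{X}$ and $\zeta \in \mathcal{Z}$. So any $u \in \mathcal{X} - \mathcal{X}$ and $v \in \mathcal{Z} - \mathcal{Z}$ are orthogonal. For a projection $p$, the operator $2p - 1$ is unitary, and we get
\begin{equation}\label{variance}
2 |\langle p v, u \rangle| = |\langle (2p-1) v, u \rangle| \leq \tfrac12 \big( \|u\|^2 + \|v\|^2 \big).
\end{equation}

Fix $K \geq 1$ and set $\delta = C\sqrt{6/K}$.

\begin{claim}\label{small}
Let $I$ be an interval of $K$ integers, let $\xi \in \mathcal{X}$ and let $\zeta_c \in \mathcal{Z}$ for $c \in I$. Then
\begin{equation*}
\frac1K \sum_{c \in I} |\langle P(\kappa_i^c S_i) \zeta_c, \xi \rangle| \leq \delta.
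\end{equation*}
The same holds with the roles of $\mathcal{X}$ and $\mathcal{Z}$ exchanged.
\end{claim}

\begin{proof}[Proof of Claim \ref{small}]
By \eqref{clopen}, the inner products do not change if we replace $S_i$ by $S_i' = \bigsqcup_{n \geq K} S_{i,n}$. By \eqref{overlap}, we have $\sum_{c \in I} \|P(\kappa_i^c S_i') \xi\|^2 \leq 6C$. The Cauchy--Schwarz inequality gives the result.
\end{proof}

Define random words by $w_0 = 1$ and $w_{\ell+1} = s_i^c w_\ell$, where $(i,c)$ is uniform in $\{1, \dots, r\} \times \{1, \dots, K\}$ and independent of $w_\ell$. Fix $\ell$ for the moment, and put
\begin{equation*}
\xi_{i,c} = \E[\xi_{s_i^c w_\ell}], \qquad \xi_i = \frac1K \sum_{c=1}^K \xi_{i,c}, \qquad \xi^{(\ell)} = \E[\xi_{w_\ell}],
\end{equation*}
so that $\xi^{(\ell+1)} = \frac1r \sum_i \xi_i$. Define $\zeta_{i,c}$, $\zeta_i$ and $\zeta^{(\ell)}$ in the same way. Set
\begin{equation*}
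b_{\ell,i} = \langle P(S_i) \zeta^{(\ell)}, \xi^{(\ell)} \rangle, \qquad b_\ell = \frac1r \sum_{i=1}^r |b_{\ell,i}| \in [0, C].
\end{equation*}
We now bound from below the three terms in the decomposition
\begin{equation}\label{pythagoras}
C \geq \frac{1}{rK} \sum_{i,c} \|\xi_{i,c} - \xi_i\|^2 + \frac1r \sum_i \|\xi_i - \xi^{(\ell+1)}\|^2 + \|\xi^{(\ell+1)}\|^2,
\end{equation}
each one averaged with the corresponding term for $\zeta$.

{\em The first term.} By \eqref{covariance}, $\langle P(\kappa_i^c S_i) \zeta_{i,c}, \xi_{i,c} \rangle = b_{\ell,i}$ for every $c$. When we expand $\langle P(\kappa_i^c S_i)(\zeta_{i,c} - \zeta_i), \xi_{i,c} - \xi_i \rangle$, each of the three other terms has modulus at most $\delta$ on average over $c$, by Claim \ref{small}. Then \eqref{variance} gives
\begin{equation*}
\frac{1}{2rK} \sum_{i,c} \big( \|\xi_{i,c} - \xi_i\|^2 + \|\zeta_{i,c} - \zeta_i\|^2 \big) \geq 2 b_\ell - 6\delta.
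\end{equation*}

{\em The second term.} For $y \in G_m$, \eqref{covariance} gives
\begin{equation*}
\langle P(S_i) \zeta_y, \xi_i \rangle = \E \Big[ \frac1K \sum_{c=1}^K \nu_{w_\ell, s_i^{-c} y}(\kappa_i^{-c} S_i) \Big].
\end{equation*}
By Claim \ref{small}, it follows that $|\langle P(S_i) \zeta, \xi_i \rangle| \leq \delta$ for all $\zeta \in \mathcal{Z}$. Symmetrically, $|\langle P(S_i) \zeta_i, \xi \rangle| \leq \delta$ for all $\xi \in \mathcal{X}$. So the inner product $\langle P(S_i)(\zeta_i - \zeta^{(\ell+1)}), \xi_i - \xi^{(\ell+1)} \rangle$ is within $3\delta$ of $b_{\ell+1,i}$. Then \eqref{variance} gives
\begin{equation*}
\frac{1}{2r} \sum_i \big( \|\xi_i - \xi^{(\ell+1)}\|^2 + \|\zeta_i - \zeta^{(\ell+1)}\|^2 \big) \geq 2 b_{\ell+1} - 6\delta.
\end{equation*}

{\em The third term.} By \eqref{cover} and $P(\{0\}) = 0$, the operator $N = \sum_i P(S_i)$ satisfies $1 \leq N \leq r$. So $(r+1-2N)/(r-1)$ is a contraction. Evaluating it on $\zeta^{(\ell+1)}$ and $\xi^{(\ell+1)}$ gives
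\begin{equation*}
\frac12 \big( \|\xi^{(\ell+1)}\|^2 + \|\zeta^{(\ell+1)}\|^2 \big) \geq \frac{r+1}{r-1} - \frac{2r}{r-1} b_{\ell+1}.
\end{equation*}

Inserting these three estimates in \eqref{pythagoras}, we obtain
\begin{equation*}
C \geq \frac{r+1}{r-1} + 2 b_\ell - \frac{2}{r-1} b_{\ell+1} - 12\delta \geq \frac{r+1}{r-1} + 2(b_\ell - b_{\ell+1}) - 12\delta.
\end{equation*}
This holds for every $\ell$, and the sequence $(b_\ell)$ is bounded. Averaging over $\ell$ gives $C \geq \frac{r+1}{r-1} - 12\delta$. Now let $K \to \infty$.
\end{proof}

\subsection{Proof of Theorem A}

\begin{theo}[Theorem A]\label{exact}
The group $G_m$ is finitely generated and ICC, $\Lambda_{\cb}(G_m) = 1 + 1/m$, and $(G_m, A)$ has relative property {\rm (T)}.
\end{theo}

\begin{proof}
The first two properties follow from Lemma \ref{icc}. Note that $1 + 1/m = \frac{r+1}{r-1}$.

For the upper bound, define $\varphi_n$ to be zero outside $A_{n+1}$. For $a \in A_{n+1}$, with component $(z_1, \dots, z_r)$ in $V_{n+1}^r$, set
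\begin{equation}\label{signed}
\varphi_n(a) = \frac{1}{r-1} \Big( \sum_{k=1}^r 1_{\{z_k = 0\}} - 1_{\{z_1 + \dots + z_r = 0\}} \Big).
\end{equation}
Condition (1) of Theorem \ref{upper} is clear. Each of the $r+1$ terms is the indicator function of a subgroup, so $\|\varphi_n\|_B \leq \frac{r+1}{r-1}$. Let $a \in E_i \cap A_{n+1}$. Then the $z_k$ with $k \neq i$ have a common value $z$. Since $r-1$ is even, $z_1 + \dots + z_r = z_i$, and therefore $\varphi_n(a) = 1_{\{z = 0\}}$. This shows that the restriction of $\varphi_n$ to $E_i$ is the indicator function of $B_{i,0} \oplus \dots \oplus B_{i,n}$, which is $\kappa_i$-invariant. So Theorem \ref{upper} gives $\Lambda_{\cb}(G_m) \leq \frac{r+1}{r-1}$.

For the lower bound, let $\phi$ be finitely supported with $\|\phi\|_{\cb} \leq C$, and write $\phi(x^{-1}y) = \langle q(y), p(x) \rangle$ with $\|p\|^2, \|q\|^2 \leq C$. Consider the vector-valued $L^2$-space over the finite group $A_n$, with normalized counting measure and the translation action of $A_n$. The vectors $\xi_x : b \mapsto p(bx)$ and $\zeta_y : b \mapsto q(by)$ satisfy \eqref{coefficient} for all $a \in A_n$. Taking an ultraproduct over $n$, we get a representation $\pi$ of $A$ and vectors satisfying \eqref{coefficient} for all $a \in A$. The $A$-invariant vectors contribute
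\begin{equation*}
\lim_n \frac{1}{|A_n|} \sum_{a \in A_n} \phi(x^{-1} a y) = 0
\end{equation*}
to these coefficients, so we may restrict $\pi$ to their orthogonal complement. Theorem \ref{lower} now applies to any approximate identity bounded by $C$, and gives $\Lambda_{\cb}(G_m) \geq \frac{r+1}{r-1}$.

Finally, suppose that a unitary representation $\pi$ of $G_m$ has a sequence of almost invariant unit vectors $v_k$ but no nonzero $A$-invariant vector. Then $\phi_k(g) = \langle \pi(g) v_k, v_k \rangle$ satisfies \eqref{coefficient} with $\xi^k_x = \zeta^k_x = \pi(x) v_k$ and $C = 1$. This contradicts Theorem \ref{lower}.
\end{proof}

\subsection{Proof of Theorem B}

\begin{theo}[Theorem B]\label{allvalues}
For every $\lambda \in [1, \infty]$, there is a $2$-generated ICC group $\Gamma$ with $\Lambda_{\cb}(\Gamma) = \lambda$.
\end{theo}

\begin{proof}
For $\lambda = 1$ take the free group $\F_2$, so assume that $\lambda > 1$. Set $n_j = 7^{j+1}$ for $j \geq 0$. We first choose integers $m_j \geq 1$ with
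\begin{equation}\label{product}
\prod_{j \geq 0} (1 + 1/m_j)^{n_j} = \lambda.
\end{equation}
If $\lambda = \infty$, take $m_j = 1$. Otherwise, put $\varepsilon_0 = \log \lambda$. Given $\varepsilon_j > 0$, let $m_j$ be the least integer $\geq 1$ for which $\varepsilon_{j+1} = \varepsilon_j - n_j \log(1 + 1/m_j)$ is positive. The case $m_j = 1$ occurs only finitely often. When $m_j \geq 2$, minimality and the inequality $(1 + 1/m_j)^2 \geq 1 + 1/(m_j - 1)$ give $\varepsilon_{j+1} \leq \varepsilon_j/2$. So $\varepsilon_j \to 0$, which is \eqref{product}.

Write $L_j = H_{m_j}$, and let $h_{j,1}, h_{j,2}, h_{j,3}$ generate $L_j$ (Lemma \ref{icc}). By Theorem \ref{exact} and Proposition \ref{permanence}(3),
\begin{equation*}
\Lambda_{\cb}([L_j, L_j]) = \Lambda_{\cb}(L_j) = 1 + 1/m_j.
\end{equation*}
Let $f_j : \Z/n_j\Z \to L_j$ take the values $h_{j,1}, h_{j,2}, h_{j,3}$ at the points $0$, $7^j$, $3 \cdot 7^j$, and the value $1$ elsewhere. In the product of wreath products $\prod_j (L_j \wr \Z/n_j\Z)$, let $f = (f_j)_j$ and let $t$ be the shift by $1$ in every factor. Define
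\begin{equation*}
\Gamma = \langle f, t \rangle, \qquad N = \bigoplus_{j \geq 0} [L_j, L_j]^{\Z/n_j\Z}.
\end{equation*}
The subgroup $N$ is normal in the full product.

Let $k \neq 0$ have $7$-adic valuation $j$, and compare $f$ with $t^k f t^{-k}$. In the factors of index less than $j$ they are equal. In the factors of index greater than $j$ they have disjoint supports. In the factor of index $j$ their supports meet in exactly one point, because each nonzero residue modulo $7$ is a difference of two elements of $\{0, 1, 3\}$ in exactly one way. So $[f, t^k f t^{-k}]$ is supported at one point of one factor, where its value is $[h_{j,a}, h_{j,b}]$. All triples $(j, a, b)$ with $a \neq b$ occur in this way. Conjugating by $t$ moves the point. Conjugating by suitable elements $t^l f t^{-l}$ conjugates the value by any generator of $L_j$. Hence $N \subset \Gamma$, and the conjugates of $f$ under $\langle t \rangle$ commute modulo $N$. In particular $\Gamma/N$ is metabelian. By Proposition \ref{permanence} and \eqref{product},
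\begin{equation*}
\Lambda_{\cb}(\Gamma) = \Lambda_{\cb}(N) = \prod_{j \geq 0} (1 + 1/m_j)^{n_j} = \lambda.
\end{equation*}

It remains to check that $\Gamma$ is ICC. Let $\gamma \in \Gamma$ have a nontrivial $j$-th coordinate. If this coordinate involves a nonzero shift, then $\gamma$ commutes with no nontrivial element of the copy of $[L_j, L_j]$ at the point $0$. Otherwise it takes a nontrivial value at some point, and that value has infinitely many conjugates under $[L_j, L_j]$ by Lemma \ref{icc}. In both cases, $\gamma$ has infinitely many conjugates under $N$.
\end{proof}

Corollary B follows by applying Proposition \ref{permanence}(4) to $L(\Gamma)$ and ${\rm C}^*_r(\Gamma)$.

\section{Free Krieger algebras}\label{krieger}

Keep the notation of Subsection \ref{groups}. Let $Q = L(A) \cong L^\infty[0,1]$ and $Q_i = L(E_i)$, and let $E_{Q_i} : Q \to Q_i$ be the trace preserving conditional expectation. Regard $\kappa_i$ as an automorphism of $Q_i$, and define
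\begin{equation*}
\eta = \sum_{i=1}^r (\kappa_i + \kappa_i^{-1}) \circ E_{Q_i}.
\end{equation*}
Let $\widetilde{G}_m$ be the HNN extension obtained from $G_m$ by adding stable letters $t_1, \dots, t_r$, where $t_i$ centralizes $E_i$.

We use two standard facts about operator-valued semicircular elements \cite{Sh99, NSS02}. First, let $Q_0 \subset Q$, and let $Y$ be a $Q_0$-valued semicircular element with covariance $\eta_0$ which is free from $Q$ over $Q_0$. Then $Y$ is $Q$-valued semicircular with covariance $\eta_0 \circ E_{Q_0}$. Secondly, a sum of $Q$-valued semicircular elements that are free over $Q$ is $Q$-valued semicircular, and the covariances add.

\begin{theo}[Corollary A]
We have $\Phi(Q, \eta) \cong L(\widetilde{G}_m)$. This is a ${\rm II_1}$ factor without the Haagerup property, and $\Lambda_{\cb}(\Phi(Q, \eta)) = 1 + 1/m$.
\end{theo}

\begin{proof}
The functions \eqref{signed} satisfy the assumptions of Theorem \ref{upper} for $\widetilde{G}_m$ as well. Since $G_m \subset \widetilde{G}_m$, we get $\Lambda_{\cb}(\widetilde{G}_m) = 1 + 1/m$. The proof of Lemma \ref{icc} shows that $\widetilde{G}_m$ is ICC. The pair $(\widetilde{G}_m, A)$ has relative property (T) and $A$ is infinite. So $\widetilde{G}_m$ fails the Haagerup property, and so does $L(\widetilde{G}_m)$ by \cite{Ch83}. It remains to prove the isomorphism.

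The group $\widetilde{G}_m$ is the amalgamated free product over $A$ of the groups $A \ast_{E_i} (E_i \rtimes \langle s_i, t_i \rangle)$, where $\langle s_i, t_i \rangle \cong \F_2$. Choose a quarter-circular generator $b_i$ of $W^*(t_i)$ with $\tau(b_i^2) = 1$. By Voiculescu's polar decomposition \cite{Vo90}, $c_i = s_i b_i$ is a circular element, and it generates $W^*(s_i, t_i)$. We have $c_i d = \kappa_i(d) c_i$ for $d \in Q_i$, and $E_{Q_i}$ agrees with the trace on $W^*(s_i, t_i)$. Put $Y_i = c_i + c_i^*$. For $d_1, \dots, d_{n-1} \in Q_i$, and with the notation $c_i^{+} = c_i$ and $c_i^{-} = c_i^*$, we get
\begin{equation*}
E_{Q_i}(Y_i d_1 Y_i \cdots d_{n-1} Y_i) = \sum_{\epsilon \in \{\pm 1\}^n} \tau(c_i^{\epsilon_1} \cdots c_i^{\epsilon_n}) \prod_{j=1}^{n-1} \kappa_i^{\epsilon_1 + \dots + \epsilon_j}(d_j).
\end{equation*}
The trace counts the non-crossing pairings that match opposite signs. So these are the moments of a $Q_i$-valued semicircular element with covariance $\kappa_i + \kappa_i^{-1}$. By the two facts recalled above, $Y = \sum_i Y_i$ is $Q$-valued semicircular with covariance $\eta$. Thus $W^*(Q, Y) \cong \Phi(Q, \eta)$.

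We finally show that $W^*(Q, Y)$ contains every $c_i$. The left and right actions of $Q$ on $L^2(\widetilde{G}_m)$ give a spectral measure on $X \times X$. For $a, a' \in A$, the inner product $\langle a c_i a', c_i \rangle$ equals $1$ if $a' \in E_i$ and $a = \kappa_i(a')$, and equals $0$ otherwise. So the spectral measure of $c_i$ is the Haar measure on the annihilator of the graph of $\kappa_i$. Likewise, that of $c_i^*$ is the Haar measure on the annihilator of the graph of $\kappa_i^{-1}$. The intersection of any two of these $2r$ graphs has infinite index in both. Indeed, $E_i \cap E_j$ has infinite index in $E_i$ for $i \neq j$, and $\kappa_i^2$ has no nonzero fixed vector in $B_{i,n}$ for $n \geq 1$. Hence the $2r$ measures are mutually singular, and $c_i$ is the image of $Y$ under a spectral projection. Such projections preserve $L^2(W^*(Q,Y))$. So $c_i \in W^*(Q,Y)$ for all $i$, and $W^*(Q,Y) = L(\widetilde{G}_m)$.
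\end{proof}

\begin{rem}
Unlike the main examples of \cite{HS11}, these factors are not solid, since $E_i$ commutes with the non-amenable group $\langle A, t_i \rangle$. We do not know which values $\Lambda_{\cb}$ takes on strongly solid factors, nor which values it takes on finitely presented groups.
\end{rem}

\end{document}
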